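\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Main}{Main Theorem}
\newtheorem{Mainf}[Thm]{First Main Theorem}
\newtheorem{Mains}[Thm]{Second Main Theorem}
\newtheorem{Maint}[Thm]{Third Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Emp}[Thm]{}

\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\ad}{^{\mathrm{ad}}}
\newcommand{\bs}{\backslash}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\Gm}{\Gamma}
\newcommand{\Dt}{\Delta}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
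\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[GAGA for the basic locus]{GAGA for the basic locus\\ of a Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Introduction}
\medskip

Let $\Dt$ be a neat congruence group acting on a Hermitian symmetric domain
$\C{D}$. The quotient $S=\Dt\bs\C{D}$ is a quasi-projective variety defined over
a number field, so for every prime $p$ it gives rise to a $p$-adic analytic space
$S\an$.

Cherednik \cite{Ch} and Drinfeld \cite{Dr} found primes at which a Shimura curve
is a quotient of the $p$-adic upper half-plane. Rapoport and Zink \cite{RZ} and
Varshavsky \cite{Va} did the same for certain unitary Shimura varieties and
Drinfeld's space $\Omega$ of higher dimension. Varshavsky's proof rests on two
properties of $\Omega$. Its quotient by any torsion-free cocompact lattice is
algebraic \cite{Mus,Ku}, and all vector bundles and finite coverings on such a
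quotient are algebraic as well. He asked for further $p$-adic symmetric spaces
with algebraizable arithmetic quotients.

The natural candidates are the basic local Shimura varieties \cite{RZ,SW}. They
uniformize, however, only an open subset $U\subset S\an$, the \emph{basic locus}
(see \cite{RZ,PR,GLX,DHKZ}, and \cite{ShW} for recent work). This subset is almost
never compact, so the usual GAGA theorems do not apply to it. For a modular curve
of level prime to $p$, it is the union of the supersingular discs.

We show that compactness can be replaced by a condition on the rank of the
uniformizing group. When this rank is at least two, both properties of $\Omega$
survive.

To be precise, fix a prime $p$ and an isomorphism $\B{C}\cong\B{C}_p$. Take any
Shimura datum of dimension $d\geq 1$, with group $G$ and Hodge cocharacter $\mu$.
Let $K=K_pK^p\subset G(\B{A}_f)$ be a neat compact open subgroup, and let $S$ be a
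connected component of the Shimura variety of level $K$ over $\B{C}_p$. Let
$U\subset S\an$ be the basic locus, and let $J$ be the inner form of $G_{\B{Q}_p}$
attached to the basic class (see \ref{E:Newton} and \ref{D:basic}). Write
$J\ad=\prod J_i$ as a product of $\B{Q}_p$-simple groups, and set
$$r:=\min\,\{\rk_{\B{Q}_p}J_i\;|\;\mu\text{ is non-trivial on the $i$-th factor}\}.$$

\begin{Main}
a) For every algebraic vector bundle $V$ on $S$, the restriction map
$H^i(S,V)\to H^i(U,V\an)$ is an isomorphism for $i<r$.

b) If $r\geq 2$, then every analytic vector bundle on $U$ is the restriction of a
unique reflexive algebraic coherent sheaf on $S$. In particular,
$\Pic(S)\cong\Pic(U)$.

c) If $r\geq 2$, then restriction from $S$ to $U$ is an equivalence on vector
bundles with flat connection, and also on finite \'etale coverings.
\end{Main}

There is no assumption on the type of the datum, on the ramification of $G$ at $p$,
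or on $K_p$. The variety $S$ need not be compact, and objects on $U$ are not
subject to any growth condition. For Siegel varieties of genus $g$ one has
$r=\lfloor g/2\rfloor$. For data of type $E_6$ or $E_7$ one has $r\geq 2$ at every
prime. In the situation of \cite{Va} one has $r=d$ and $U=S\an$. Part c) fails for
$r=1$ (see \ref{E:sharp}).

If the datum is of Hodge type, then $U=\Gm\bs M$, where $M$ is a component of a
local Shimura variety and $\Gm\subset J(\B{Q}_p)$ is a congruence group. For
$r\geq2$ we deduce that \emph{every} subgroup $\Gm'\subset\Gm$ of finite index,
congruence or not, has an algebraizable quotient. Namely,
$$\Proj\bigoplus_{n\geq 0}H^0(M,\omega_M^{n})^{\Gm'}$$
is the Baily--Borel compactification of an arithmetic quotient of $\C{D}$, and it
contains $\Gm'\bs M$ as an open subset. This gives a surjection
$\widehat{\Dt}\to\widehat{\Gm}$ between the profinite completions of the real and
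the $p$-adic groups, which transfers finiteness of the congruence kernel from $\Dt$
to $\Gm$.

The proof has two halves. First we show that $U$ is an increasing union of tubes
around projective complete intersections of dimension $r$. The reason is that the
non-basic strata of the flag variety have codimension greater than $r$, which comes
down to counting simple reflections in an affine Weyl group. To carry this over to
$S$, we approximate the Hodge--Tate period map by algebraic automorphic forms. Then
we prove a GAGA theorem for any increasing union of such tubes. Grothendieck's
Lefschetz theory algebraizes a vector bundle along a complete intersection, and the
main point is to show that the resulting formal isomorphism converges on all of $U$.

Several ideas are borrowed. Pseudoconcavity was used as a substitute for compactness
in the theory of complex automorphic functions by Andreotti and Grauert \cite{AG}.
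Approximation of the period map by automorphic forms is due to Scholze \cite{Sch} in
the Hodge type case (see also \cite{PS}). We use Witaszek's theorem \cite{Wi} in
place of perfectoidness, and this is why all data can be treated. Proving convergence
by moving a subvariety in a family goes back, over $\B{C}$, to Hirschowitz \cite{Hi}.
In characteristic $p$, the closest relatives of our concavity theorem are the
affineness theorems for Ekedahl--Oort strata \cite{Oo,GK}. The link between
supersingular points and the congruence subgroup problem is Ihara's \cite{Ih}.

The first section contains the results on tubes and does not involve Shimura
varieties. The second proves the concavity of the basic locus. The third deduces the
Main Theorem and the results on uniformization.

Two limitations should be stated. We do not produce new symmetric spaces with
\emph{compact} quotients. Also, the statements about $\Gm$ are proved only for data
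of Hodge type, where we can quote the uniformization of $U$. The Main Theorem does
not use that uniformization.

\bigskip
\centerline{\bf Notation and conventions}
\medskip

1) We write $C:=\B{C}_p$, and $k$ for its residue field. Analytic spaces are those
of Berkovich \cite{Be}, and affinoid domains are strict.

2) For a point $x$ of an analytic space, $\C{H}(x)$ is its completed residue field,
and $s(x)$ is the transcendence degree over $k$ of the residue field of $\C{H}(x)$.
The dimension of a point of a $k$-variety is the dimension of its closure.

3) For a tuple $t=(t_0,\dots,t_n)$ of sections of a line bundle we set
$|t|:=\max_i|t_i|$, computed in a local trivialization. Ratios and inequalities
between tuples of sections of the same bundle do not depend on the trivialization.

4) If $t$ has no common zeros on $X$, then $\red_t:X\an\to\B{P}^n_k$ is the map
defined by $t$, followed by reduction. The preimage under $\red_t$ of an open set is
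closed.

5) We use the following facts about a connected smooth analytic space (see
\cite[\S3.3]{Be}). A section of a vector bundle is determined by its formal germ at
one point. The complement of a nowhere dense analytic subset is connected. Sections
of vector bundles extend across analytic subsets of codimension at least two.

\section{Basic definitions and constructions}

In \ref{SS:tubes}--\ref{SS:GAGA}, $X$ is a connected normal projective variety of
dimension $d$ over $C$, and $S\subset X$ is a smooth dense open subscheme. We fix
$0\leq r\leq d$ and set $m:=d-r$.

\subsection{Tubes} \label{SS:tubes}

\begin{Def}
An \emph{$r$-tube} is an open subset of $X\an$ of the form $T=\{|g|<|u|\}$, where
$g=(g_1,\dots,g_m)$ and $u=(u_0,\dots,u_l)$ are tuples of sections of an ample line
bundle $L$, and $u$ has no common zeros. (For $m=0$ this means that $T=X\an$.)

An open subset $U\subset S\an$ is \emph{$r$-concave} if each compact subset of $U$
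lies in an $r$-tube contained in $U$.
\end{Def}

\begin{Emp} \label{E:tubes}
We record three elementary properties.

a) The tube does not change if all $g_i$ and $u_j$ are raised to the same power, or
if sufficiently small sections are appended to $u$. So we may assume that $L$ is very
ample and that $u$ spans $H^0(X,L)$.

b) A closed subvariety of $X$ of dimension at least $m$ meets $\{g=0\}$. Hence a
closed subvariety disjoint from an $r$-tube has codimension greater than $r$.

c) A compact subset of $\{|g|<|u|\}$ lies in $\{|g|<|cu|\}$ for some $c\in C^\times$
with $|c|<1$. Since $X\an$ is compact and metrizable, it follows that an $r$-concave
set $U$ is the union of an increasing sequence of $r$-tubes whose closures are
contained in $U$.
\end{Emp}

Tubes will be constructed by the following lemma.

\begin{Lem} \label{L:crit}
Let $Q$ and $B$ be compact subsets of $X\an$, and let $t$ be a tuple of sections of
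an ample line bundle without common zeros. Suppose that

a) the Zariski closures $\bar Q$ and $\bar B$ of $\red_t(Q)$ and $\red_t(B)$ are
disjoint;

b) every point of $\red_t(B)$ has dimension less than $m$.

\noindent Then some $r$-tube contains $Q$ and does not meet $B$.
\end{Lem}

\begin{proof}
Let $\xi$ be a generic point of $\bar B$. As $O$ runs over the open neighbourhoods of
$\xi$, the sets $B\cap\red_t^{-1}(O)$ form a filtered family of non-empty compact
sets. A point of their intersection reduces to a generalization of $\xi$ in $\bar B$,
that is, to $\xi$. Hence $\dim\bar B<m$.

For large $e$, the forms of degree $e$ vanishing on $\bar Q$ have no base points on
$\bar B$. So $m$ general such forms have no common zero on $\bar B$. Lift them to
forms $P_1,\dots,P_m$ over $\C{O}_C$, and take $g_i:=P_i(t)$ and $u_j:=t_j^e$.
\end{proof}

\subsection{Cohomology of tubes}

\begin{Prop} \label{P:coh}
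Let $T\subset S\an$ be an $r$-tube, and let $V$ be a vector bundle on $S$. Then
$H^i(S,V)\to H^i(T,V\an)$ is an isomorphism for $i<r$. In particular, $T$ is
connected if $r\geq1$.
\end{Prop}

\begin{proof}
We may assume that $r\geq 1$ and that $u$ is as in \ref{E:tubes} a), so that
$l\geq d\geq 1$. Embed $X$ by $(u:g)$ in $\B{P}:=\B{P}^{l+m}$, with coordinates
$(x_0:\dots:x_l:y_1:\dots:y_m)$. Set $\B{T}:=\{|y|<|x|\}$ and
$W:=\B{P}\sm(X\sm S)$. Then $S$ is closed in $W$, and we have $T=\B{T}\cap X\an$ and
$\B{T}\subset W\an$.

We claim that if a coherent sheaf $F$ on $W$ has projective dimension at most $c$ at
every point, then $H^i(W,F)\to H^i(\B{T},F\an)$ is an isomorphism for $i<l-c$. For
$F=V$ one can take $c=l+m-d$, and the proposition follows.

I) Let $F=\C{O}(a)$. By \ref{E:tubes} b), the complement of $W$ has codimension
greater than $l$, so $H^i(W,\C{O}(a))=H^i(\B{P},\C{O}(a))$ for $i<l$.

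For $\rho<1$ in $|C^\times|$, cover $\B{T}_\rho:=\{|y|\leq\rho|x|\}$ by the $l+1$
affinoids on which $|x_j|=|x|$. The \v{C}ech complex of $\C{O}(a)$ is a completed
direct sum of finite complexes, indexed by the monomials $x^\beta y^\alpha$ of degree
$a$ with $\alpha\geq0$. Each summand depends only on the set $\{j\,|\,\beta_j<0\}$.
As in the computation of the cohomology of $\B{P}^l$, it has cohomology in degree $0$
if this set is empty, in degree $l$ if this set is everything, and none otherwise.
Thus $H^0(\B{T}_\rho,\C{O}(a))$ consists of the forms of degree $a$, and
$H^i(\B{T}_\rho,\C{O}(a))=0$ for $0<i<l$. These groups do not depend on $\rho$, so
the same is true for $\B{T}$. This proves the claim for $\C{O}(a)$.

II) Let $F$ be locally free. Dualizing a resolution of $F^\vee$, we get an exact
sequence $0\to F\to F^0\to F^1\to\cdots$ whose terms $F^j$ are sums of sheaves
$\C{O}(a)$. By I), for $i<l$ both groups in the claim equal the $i$-th cohomology of
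the complex $H^0(W,F^\bullet)=H^0(\B{T},F^\bullet)$.

III) For $c>0$, write $F$ as a quotient of a locally free sheaf. The kernel has
projective dimension at most $c-1$, and the claim follows by induction from the five
lemma.
\end{proof}

\subsection{Convergence of formal sections}

In this subsection $1\leq r<d$, and $U\subset S\an$ is $r$-concave. We fix a compact
subset $Q\subset U$ and a point $z\in U(C)$ outside $Q$.

\begin{Lem} \label{L:pointed}
There exist a line bundle $L$, which is the square of a very ample one, and tuples
$g=(g_1,\dots,g_m)$ and $v=(v_1,\dots,v_n)$ of sections of $L$ vanishing at $z$, such
that

a) $v$ spans the space of all sections of $L$ vanishing at $z$;

b) the open set $T_z:=\{|g|<|v|\}$ satisfies $Q\subset T_z\subset U$;

c) the scheme $Z:=\{g=0\}$ is smooth and connected of dimension $r$.
\end{Lem}

\begin{proof}
Choose an $r$-tube $\{|g|<|u|\}\subset U$ containing $Q$ and $z$, with $u$ as in
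\ref{E:tubes} a). Changing $u$ by a matrix in $\mathrm{GL}_{l+1}(\C{O}_C)$, we may
assume that $u':=(u_1,\dots,u_l)$ vanishes at $z$. Subtracting $(g_i/u_0)(z)\,u_0$
from $g_i$, we may assume that $g$ vanishes at $z$. Neither step changes the tube.

The only common zero of $u'$ is $z$. So on $Q$ we have $|u'|\geq\varepsilon|u|$ and
$|g|\leq\rho|u|$ for some $\varepsilon>0$ and $\rho<1$. Take an even $N$ with
$\rho^N<\varepsilon$. Let $v$ consist of the products $u_ju_{j'}^{N-1}$ with $j\geq1$
and $j'\geq 0$, together with a basis of the sections of degree $N$ vanishing at $z$,
scaled so that $|v|\leq|u|^N$. Then a) and b) hold for $v$ and the tuple $(g_i^N)$.

They still hold for $(g_i^N)-Av$, where $A$ is any matrix with entries of absolute
value less than $1$. Such matrices are Zariski dense, and the zeros of the resulting
tuple lie in $T_z\cup\{z\}\subset S\an$. So for general $A$ the zero scheme is smooth
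of dimension $r$, by Bertini's theorem. It is connected because it is a complete
intersection of ample divisors and $r\geq 1$.
\end{proof}

Note that $Z\an\sm\{z\}\subset T_z$.

\begin{Prop} \label{P:conv}
The set $T_z$ is connected. If $\C{A}$ is a vector bundle on $U$ and $\hat\sigma$ is a
section of its formal completion along $Z$, then there is a section of $\C{A}$ over
$T_z$ which induces $\hat\sigma$ along $Z\sm\{z\}$.
\end{Prop}

\begin{proof}
{\bf Step 1.} We deform $Z$, keeping the point $z$ fixed. Let $P$ be the open unit
polydisc in the space $\B{A}^{mn}$ of $m\times n$ matrices, and set
$$\C{Z}:=\{(x,A)\in X\an\times P\;|\;g(x)=Av(x)\},\qquad
\C{Z}':=\C{Z}\sm(\{z\}\times P).$$
Let $\alpha:\C{Z}\to P$ and $\beta:\C{Z}\to U$ be the projections. Then $\alpha$ is
projective, $\alpha^{-1}(0)=Z\an$, and $\beta(\C{Z}')\subset T_z$. Over the part of
$T_z$ where $|v_j|=|v|$, the equations can be solved for the $j$-th column of $A$.
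Hence over this part $\C{Z}'$ is a product with an open polydisc. In particular,
$\C{Z}'$ is smooth and surjects onto $T_z$.

By Lemma \ref{L:pointed} c), there is a Zariski neighbourhood $O$ of $0$ in
$\B{A}^{mn}$ over which the family $\{g=Av\}$ is smooth with geometrically connected
fibres. Therefore $\alpha^{-1}(P\cap O\an)$ is smooth and connected, and so is its
intersection with $\C{Z}'$. This intersection is dense in $\C{Z}'$, because $\C{Z}'$
is open in the analytification of an irreducible variety, namely an affine bundle
over $S\sm\{z\}$. So $\C{Z}'$ and $T_z$ are connected.

{\bf Step 2.} We show that $\beta^*\hat\sigma$ is meromorphic on $\C{Z}$. The sheaf
$\C{K}:=\alpha_*\beta^*\C{A}$ is coherent, and by the theorem on formal functions
$\beta^*\hat\sigma$ is an element of its completed stalk $\widehat{\C{K}}_0$ (see
\cite{Ki}). Let $\C{I}$ be the ideal of $\{z\}\times P$ in $\C{Z}$, and consider the
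maps of coherent sheaves
$$\varphi_e:\C{K}\to\C{J}_e:=\alpha_*(\beta^*\C{A}/\C{I}^e\beta^*\C{A}).$$
The jet of $\hat\sigma$ at $z$ pulls back to a section $\sigma_e$ of $\C{J}_e$
\emph{over all of $P$}, and $\varphi_e(\beta^*\hat\sigma)=\sigma_e$ in the completed
stalk at $0$.

Near $0$ the sheaves $\C{J}_e$ are locally free. So the kernels of the $\varphi_e$ on
the stalk $\C{K}_0$ form a decreasing sequence of submodules with torsion-free
quotients. Such a sequence stabilizes, by considering ranks. Its intersection is
zero, since the preimage of a small polydisc is smooth and connected. Fix $e$ such
that $\varphi_e$ is injective on $\C{K}_0$, and hence on $\widehat{\C{K}}_0$.

By faithful flatness, the image of $\sigma_e$ in the cokernel of $\varphi_e$ vanishes
near $0$. Theorems A and B for $P$ (see \cite{Ki}) now give a function $h$ on $P$ with
$h(0)\neq0$ and a section $\tau\in H^0(P,\C{K})=H^0(\C{Z},\beta^*\C{A})$ with
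$\varphi_e(\tau)=h\sigma_e$. Then $\tau=h\cdot\beta^*\hat\sigma$ in
$\widehat{\C{K}}_0$.

{\bf Step 3.} We descend $\tau/h$ to $T_z$. Let $\nabla$ denote differentiation along
the fibres of $\beta$. The identity $h\nabla\tau=\tau\nabla h$ holds formally at a
point of $(Z\sm\{z\})\times\{0\}$, hence on all of $\C{Z}'$. So $\tau/h$ is constant
on each fibre of $\C{Z}'\to T_z$ on which $h$ is not identically zero.

In a product chart from Step 1, expand $h=\sum h_\nu w^\nu$ and
$\tau=\sum\tau_\nu w^\nu$ in the coordinates $w$ of the polydisc. We have just seen
that $h_\nu\tau_{\nu'}=h_{\nu'}\tau_\nu$ for all $\nu,\nu'$. Let $E\subset T_z$ be the
analytic subset where all the $h_\nu$ vanish, that is, where $h$ vanishes on the whole
fibre. The quotients $\tau_\nu/h_\nu$ glue to a section $\sigma$ of $\C{A}$ over
$T_z\sm E$ with $\tau=h\cdot\beta^*\sigma$. Since $h(0)\neq0$, the set $E$ does not
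meet $Z$, and $\sigma$ induces $\hat\sigma$ along $Z\sm\{z\}$.

{\bf Step 4.} It remains to prove that $\dim E<m$. Indeed, $E$ then has codimension at
least two, and $\sigma$ extends to $T_z$.

Suppose that $x\in E(C)$ is a smooth point of $E$, of dimension at least $m$. Since
$L$ is the square of a very ample bundle and $x\neq z$, the tuple $v$ spans
$L/\fr{m}_x^2L$. So the affine map which sends $A$ to the $1$-jet of $g-Av$ at $x$ is
surjective, hence open. As $x\in T_z$, there is therefore an $A\in P(C)$ such that the
$m$ components of $g-Av$ vanish at $x$ and have independent differentials on the
tangent space of $E$. By the implicit function theorem, $\{g=A'v\}$ meets $E$ for all
$A'$ near $A$. Then $h$ vanishes near $A$, hence identically, a contradiction.
\end{proof}

\subsection{GAGA results} \label{SS:GAGA}

\begin{Emp} \label{E:Leff}
We need Grothendieck's Lefschetz theorem \cite{Gr} only for a linear subspace
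$\B{P}^r\subset\B{P}^d$ with $r\geq2$ (see \cite[Ch.~IV, Thm.~1.5]{Ha}). It says that
every vector bundle on the formal completion of $\B{P}^d$ along $\B{P}^r$ comes from a
Zariski neighbourhood of $\B{P}^r$, and that every formal section of a vector bundle
on such a neighbourhood comes from a smaller neighbourhood.
\end{Emp}

\begin{Thm} \label{T:GAGA}
Let $U\subset S\an$ be $r$-concave.

a) For every vector bundle $V$ on $S$, the map $H^i(S,V)\to H^i(U,V\an)$ is an
isomorphism for $i<r$.

b) If $r\geq2$, then $F\mapsto F\an|_U$ is an equivalence from the category of
reflexive coherent sheaves on $S$ which are locally free along $U$ to the category of
vector bundles on $U$. In particular, $\Pic(S)\cong\Pic(U)$.

c) If $r\geq 2$, then restriction from $S$ to $U$ is an equivalence on vector bundles
with flat connection, and on finite \'etale coverings.
\end{Thm}

\begin{proof}
Write $U=\bigcup_j T_j$ as in \ref{E:tubes} c).

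a) For $i<r$, Proposition \ref{P:coh} shows that the inverse systems
$H^{i-1}(T_j,V\an)$ and $H^i(T_j,V\an)$ are constant. Hence
$H^i(U,V\an)=\varprojlim H^i(T_j,V\an)=H^i(S,V)$.

b) Two sheaves of the first category are locally free on a common open subscheme
$S'\subset S$ with $U\subset (S')\an$. The complement of $S'$ has codimension at least
two. So full faithfulness follows from a), applied to $S'$.

Let $\C{A}$ be a vector bundle on $U$. If $U=X\an$, then $\C{A}$ is algebraic by the
usual GAGA theorem. Otherwise $r<d$, and $U$ is not compact. We first algebraize
$\C{A}$ near a given compact set $Q\subset U$. Choose $z\in U(C)$ outside $Q$, and
take $L$, $g$, $Z$ and $T_z$ as in Lemma \ref{L:pointed}. Let $\hat X$ be the formal
completion of $X$ along $Z$. The infinitesimal neighbourhoods of $Z$ are projective,
so $\C{A}$ defines a vector bundle $\hat{\C{A}}$ on $\hat X$.

Choose sections $w_0,\dots,w_r$ of $L$ without common zeros on $Z$. The map
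$f=(w:g):X\to\B{P}^d$ is finite, and $Z=f^{-1}(\B{P}^r)$. Since $X$ is smooth along
$Z$, this map is flat over a neighbourhood of $\B{P}^r$. Applying \ref{E:Leff} to
$f_*L^a$, and using \ref{E:tubes} b) and the normality of $X$, we get
$H^0(\hat X,L^a)=H^0(X,L^a)$ for all $a$. Applying \ref{E:Leff} to $f_*\hat{\C{A}}$, we
see that $\hat{\C{A}}$ is a quotient of a finite sum of powers of $L$. The same holds
for the kernel. So $\hat{\C{A}}$ is the cokernel of a matrix with algebraic entries.
Taking the reflexive hull of the algebraic cokernel, we obtain a reflexive sheaf $F$
on $S$ and an isomorphism $\hat F\cong\hat{\C{A}}$.

The sheaf $F$ is both a cokernel and a kernel of maps of vector bundles on $S$. So
each of $\C{H}om(F\an,\C{A})$ and $\C{H}om(\C{A},F\an)$ is the kernel of a map of vector
bundles on $U$. By Proposition \ref{P:conv}, the formal isomorphism and its inverse
extend to sections of the ambient bundles over $T_z$. Since $T_z$ is connected, these
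sections lie in the kernels and are inverse to each other. Thus $F\an\cong\C{A}$ over
$T_z\supset Q$.

Taking for $Q$ the closure of $T_j$, we get reflexive sheaves $F_j$ and isomorphisms
$\psi_j:F_j\an\to\C{A}$ over $T_j$. The set $T_1$ is itself $r$-concave. By full
faithfulness for $T_1$, we may therefore assume that $F_j=F_1$ and
$\psi_j|_{T_1}=\psi_1$. As the $T_j$ are connected, the $\psi_j$ are then compatible,
and they glue to an isomorphism over $U$. The last assertion holds because a reflexive
sheaf of rank one on $S$ is invertible.

c) Full faithfulness follows from a). Let $\C{A}$ be a vector bundle on $U$, let $F$ be
its extension, and let $S'$ be the locus where $F$ is locally free.

A connection on $\C{A}$ is a splitting of its sequence of first jets. By a) it is
algebraic over $S'$, and by reflexivity it extends to $S$. The extension is flat if it
is flat on $U$. Finally, a coherent sheaf with a connection is locally free.

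Similarly, if $\C{A}$ is a finite \'etale $\C{O}_U$-algebra, then $F|_{S'}$ is a
commutative algebra. It is \'etale over an open subscheme of $S'$ whose
analytification contains $U$. By \ref{E:tubes} b) and the purity of the branch locus,
the resulting covering extends to a finite \'etale covering of $S$.
\end{proof}

\subsection{Approximation of sections}

\begin{Emp} \label{E:Wit}
We will use the following case of Witaszek's theorem \cite[Thm.~1.2]{Wi}. A line bundle
on a proper scheme over the ring of integers of a finite extension of $\B{Q}_p$ is
semiample if its restrictions to the generic and to the special fibre are semiample.
\end{Emp}

\begin{Prop} \label{P:approx}
Let $W$ be a normal projective scheme over $C$, and let $L$ be a semiample line bundle
on $W$, both defined over $\overline{\B{Q}}_p$. Let $\{O_a\}$ be a finite affinoid
covering of $W\an$. For each $a$, let $s_a=(s_{a,0},\dots,s_{a,n})$ be a tuple of
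sections of $L$ over $O_a$ without common zeros. Suppose that $|s_a-s_b|<|s_a|$ on
$O_a\cap O_b$. Then there exist $e\geq1$ and $t_0,\dots,t_n\in H^0(W,L^e)$ such that
$$|t_i-s_{a,i}^e|<|s_a|^e\quad\text{on }O_a,\text{ for all }a\text{ and }i.$$
\end{Prop}

\begin{proof}
Refining the covering, we may assume that $|s_a|=|s_{a,i(a)}|$ on $O_a$ for some index
$i(a)$, and that each $O_a$ is a rational domain in an affinoid defined over
$\overline{\B{Q}}_p$. Small perturbations of the defining functions do not change a
rational domain, and small perturbations of $s_a$ do not change the statement. So we
may assume that all the data are defined over a finite extension $E$ of $\B{Q}_p$.

Blow up a projective model of $W$ and normalize it. By \cite[Lem.~4.4]{BL}, we obtain
in this way a normal flat projective model $\fr{W}$ over $\C{O}_E$ such that each $O_a$
is the generic fibre of an open subset of the formal completion of $\fr{W}$. By
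normality, a function bounded by $1$ on the generic fibre of such an open subset is
regular on it. Hence the sections $s_{a,i(a)}$ are local generators of a formal line
bundle. It algebraizes to a model $\fr{L}$ of $L$ on $\fr{W}$.

By the hypothesis, the $s_{a,i}$ glue to sections $\bar s_i$ of $\fr{L}$ over the
reduced special fibre $\fr{W}_0$, and these have no common zeros. Their $p^j$-th powers
extend to the whole special fibre for large $j$. So $\fr{L}$ is semiample by
\ref{E:Wit}. Thus there are a proper map $f:\fr{W}\to\fr{W}'$ with $f_*\C{O}=\C{O}$, an
ample line bundle $\fr{L}'$ on $\fr{W}'$ and an integer $e_0\geq 1$ with
$\fr{L}^{e_0}=f^*\fr{L}'$.

The map from $\fr{W}_0$ to the special fibre of $\fr{W}'$ is proper and surjective with
geometrically connected fibres. So the finite part of its Stein factorization is a
universal homeomorphism. It follows that for $e=e_0p^j$ with $j$ large, the sections
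$\bar s_i^{\,e}$ come from the special fibre of $\fr{W}'$ (see \cite[Lem.~1.4]{Ke}).
After increasing $j$ they lift to $\fr{W}'$, by Serre's vanishing theorem. The
pull-backs $t_i$ of these lifts have the required property.
\end{proof}

\section{First Main Theorem}

\subsection{The basic locus}

\begin{Emp} \label{E:tower}
Let $G$, $\mu$, $K$, $S$ and $d$ be as in the introduction. Let $X$ be the Baily--Borel
compactification of $S$, and let $\bar S\to X$ be a smooth projective toroidal
compactification whose boundary has normal crossings. The line bundle
$\omega:=\det\Omega^1_{\bar S}(\log)$ is the pull-back of an ample line bundle on $X$,
also denoted by $\omega$ (see \cite[Prop.~3.4]{Mum}).

For an open normal subgroup $K'\subset K_p$, let $\bar S_{K'}$ be the normalization of
$\bar S$ in the preimage of $S$ at level $K'K^p$. Then $\bar S=\bar S_{K'}/K_p$. All
these objects are defined over $\overline{\B{Q}}$. Let $\bar S_\infty$ be the inverse
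limit of the $\bar S_{K'}$ as a diamond. Its space of rank one points is the compact
space $\bar S_\infty\an:=\varprojlim\bar S_{K'}\an$.
\end{Emp}

\begin{Emp} \label{E:HT}
Let $\Fl$ be the Hodge--Tate flag variety of the datum over $C$. It has dimension $d$.
Set $\fr{g}:=\Lie G\ad(\B{Q}_p)$, and let
$\fr{n}\subset\fr{p}\subset\fr{g}\otimes\C{O}_{\Fl}$ be the universal parabolic
subalgebra and its nilradical. The line bundle $\C{L}:=\det\fr{n}^\vee$ is
anticanonical, hence ample.

We use the following consequence of \cite{DLLZ}, valid for all Shimura data (see
\cite[\S4.4.38, Thm.~4.4.40]{BP} and \cite[\S\S1.1, 2.2, 4]{RC}). There is a
$K_p$-equivariant \emph{Hodge--Tate period map}
$$\pi:\bar S_\infty\to\Fl.$$
The pull-backs under $\pi$ of the three graded pieces of
$\fr{n}\subset\fr{p}\subset\fr{g}\otimes\C{O}_{\Fl}$ are $K_p$-equivariantly isomorphic
to pull-backs of vector bundles on $\bar S$. For $\fr{n}$, this bundle is the dual of
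$\Omega^1_{\bar S}(\log)$. In particular, $\pi^*\C{L}\cong\omega$. Here Tate twists have
been trivialized.
\end{Emp}

\begin{Emp} \label{E:Newton}
A geometric point $y$ of $\Fl$ determines a modification $\C{E}_y$ of the trivial
$G$-bundle on the Fargues--Fontaine curve, and hence a class $b(y)$ in the Kottwitz set
$B(G)$. The fibres of $y\mapsto b(y)$ are the Newton strata \cite[\S3]{CS}. In the adic
space of $\Fl$ they are locally closed, and they are stable under $G(\B{Q}_p)$,
specialization and generalization. The stratum of $b$ has Krull dimension
$d-\langle2\rho,\nu_b\rangle$, where $\nu_b$ is the Newton point of $b$ and $2\rho$ is
the sum of the positive roots (see \cite[Prop.~5.3]{CFS}, generalizing
\cite[Prop.~4.2.23]{CS}).

Exactly one basic class occurs, and its stratum is open. We denote by $J$ the
corresponding inner form of $G_{\B{Q}_p}$, and by $Y\subset\Fl\an$ the compact set of
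non-basic points. Define $r$ as in the introduction. Then $r\leq d$, since the rank of
a simple group is at most the dimension of any of its non-trivial flag varieties.
\end{Emp}

\begin{Def} \label{D:basic}
The \emph{basic locus} $U\subset S\an$ is the open set of points whose lifts to
$\bar S_\infty\an$ are not mapped by $\pi$ to $Y$.
\end{Def}

For a Siegel variety, $U(C)$ consists of the abelian varieties with good supersingular
reduction.

\begin{Mainf} \label{M:f}
The basic locus $U$ is an $r$-concave subset of $X\an$.
\end{Mainf}

\subsection{Size of the non-basic strata}

\begin{Prop} \label{P:size}
For every $y\in Y$ we have $s(y)<d-r$.
\end{Prop}

\begin{proof}
Set $b:=b(y)$. The residue field of $\C{H}(y)$ has a valuation of rank $s(y)$ which is
trivial on $k$. Since $\Fl$ is proper, it gives a chain of specializations of $y$ of
length $s(y)$ in the adic space. This chain lies in the stratum of $b$, so
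$s(y)\leq d-\langle2\rho,\nu_b\rangle$. We have to show that
$\langle2\rho,\nu_b\rangle>r$.

The class $b$ is non-basic on some $\B{Q}_p$-simple factor $G_i$ of $G\ad_{\B{Q}_p}$,
and $\mu$ is non-trivial on this factor. The other factors contribute non-negatively to
$\langle2\rho,\nu_b\rangle$, so we may replace $G$ by $G_i$. By He's theorem
\cite[Thm.~3.7]{He} (see \cite[Thm.~1.1]{HZ} for arbitrary groups), $b$ is represented
by a $\sigma$-straight element $w$ of the Iwahori--Weyl group, that is, by an element of
length $\langle2\rho,\nu_b\rangle$. Here $\sigma$ is the Frobenius.

Write $w=w'\tau$, where $w'$ lies in the affine Weyl group and $\tau$ has length zero.
Then $\tau$ represents the basic class with the same Kottwitz invariant as $b$, and
$J_i$ is the form of $G_i$ with Frobenius $\tau\sigma$. Since $G_i$ is simple,
$\tau\sigma$ permutes transitively the components of the affine Dynkin diagram. Its
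fixed points in the base alcove form an alcove of $J_i$, so it has $\rk J_i+1$ orbits on
the set of simple affine reflections.

Suppose that the length of $w$ is at most $\rk J_i$. Then a reduced word for $w'$ misses
one of these orbits. This orbit meets every component of the diagram, so the remaining
reflections generate a finite group. This group contains $w'$ and is normalized by
$\tau\sigma$. Hence $w\sigma$ acts on the apartment with finite order, and $\nu_b=0$.
This contradicts the assumption that $b$ is non-basic.
\end{proof}

\subsection{The boundary}

\begin{Prop} \label{P:bdry}
If $\tilde x\in\bar S_\infty\an$ lies over the boundary of $\bar S$, then
$\pi(\tilde x)\in Y$.
\end{Prop}

\begin{proof}
The set $\pi^{-1}(Y)$ is compact and $K_p$-stable, so it is the preimage of a closed
subset of $\bar S\an$. We may therefore assume that $\tilde x$ is a $C$-point. Set
$y:=\pi(\tilde x)$.

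The stabilizer of $\tilde x$ in $K_p$ contains the local monodromy of the tower. In a
toroidal compactification, the monodromy around a branch of the boundary is given by a
non-trivial unipotent element of $G(\B{Q})$. So $\tilde x$ is fixed by an element of
$K_p$ whose image $\gamma\in G\ad(\B{Q}_p)$ is non-trivial. Then $\gamma$ fixes $y$. It
acts trivially on the graded pieces of $\fr{n}_y\subset\fr{p}_y\subset\fr{g}_C$, because
by \ref{E:HT} these come from $\bar S$. Hence $\gamma$ lies in the unipotent radical of
the stabilizer of $y$, and $N:=\log\gamma$ is a non-zero element of
$\fr{g}\cap\fr{n}_y$.

Choose a section, not necessarily continuous, of the map of $\B{Q}_p$-algebras
$B_{\mathrm{dR}}^+\to C$. It identifies $B_{\mathrm{dR}}^+$ with $C[[\xi]]$. Since $\mu$
is minuscule, the adjoint bundle of $\C{E}_y$ is the modification of
$\fr{g}\otimes\C{O}$ given by the lattice
$$\xi^{-1}\fr{n}_y+\fr{p}_y+\xi\,\fr{g}_C[[\xi]].$$
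This lattice contains $\xi^{-1}N$. So the global section $N$ of $\fr{g}\otimes\C{O}$
defines a non-zero map from $\C{O}(1)$ to the adjoint bundle. For basic $b(y)$ the
adjoint bundle is semistable of slope zero, and there is no such map.
\end{proof}

\subsection{Completion of the proof}

\begin{Lem} \label{L:sep}
Let $Q'\subset\Fl\an$ be a compact set disjoint from $Y$. Then there are tuples $H'$ and
$H''$ of sections of a positive power of $\C{L}$, each without common zeros, such that
$|H'|<|H''|$ on $Q'$ and $|H'|>|H''|$ on $Y$.
\end{Lem}

\begin{proof}
The continuous functions $|H'|/|H''|$ form a set stable under inverses, finite maxima
and minima, and multiplication by $|C^\times|$. They separate points. Indeed, two points
are separated by some $|F_1/F_2|$, where $F_1,F_2$ are sections of a very ample power of
$\C{L}$ and $F_2$ vanishes at neither point, and one can append to $F_1$ and to $F_2$ a
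basis of sufficiently small sections.

So for $q\in Q'$ and $y\in Y$ one of these functions is less than $1$ at $q$ and greater
than $1$ at $y$. By compactness, we conclude by taking a maximum over finitely many $y$
and then a minimum over finitely many $q$.
\end{proof}

\begin{Lem} \label{L:forms}
Let $H=(H_0,\dots,H_n)$ be a tuple of sections of $\C{L}^N$ without common zeros, where
$N\geq 1$. Then there exist an open normal subgroup $K'\subset K_p$, an integer $e\geq1$
and sections $t_i\in H^0(\bar S_{K'},\omega^{Ne})$ such that
$$|t_i-\pi^*H_i^e|<|\pi^*H|^e\quad\text{on }\bar S_\infty\an.$$
\end{Lem}

\begin{proof}
Take a point $\tilde x=(x_{K'})\in\bar S_\infty\an$, and trivialize $\omega$ near its
image in $\bar S\an$. Then the $\pi^*H_i$ become functions. By the Ax--Sen--Tate
theorem, their values at $\tilde x$ lie in the completion of
$\bigcup_{K'}\C{H}(x_{K'})$. Hence for some $K'$ there is a tuple $s$ of sections of
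$\omega^N$ near $x_{K'}$ such that $|s-\pi^*H|<|\pi^*H|$ at $\tilde x$. Both sides are
continuous. So after shrinking $K'$, the inequality holds over an affinoid neighbourhood
of $x_{K'}$.

By compactness, we obtain a single $K'$, a finite affinoid covering $\{O_a\}$ of
$\bar S_{K'}\an$ and tuples $s_a$ with $|s_a-\pi^*H|<|\pi^*H|$ over $O_a$. Then
$|s_a-s_b|<|s_a|$ on $O_a\cap O_b$. Since $\omega$ is semiample, Proposition
\ref{P:approx} gives the required sections.
\end{proof}

\begin{proof}[Proof of the First Main Theorem]
Let $Q\subset U$ be compact, and set $B:=X\an\sm U$. We check the conditions of Lemma
\ref{L:crit}. Let $Q'$ be the image under $\pi$ of the preimage of $Q$ in
$\bar S_\infty\an$. It is compact, $K_p$-stable and disjoint from $Y$. By Proposition
\ref{P:bdry}, the preimage of $B$ is mapped by $\pi$ into $Y$.

Take $H=(H',H'')$ as in Lemma \ref{L:sep}, and then $K'$, $e$ and $t$ as in Lemma
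\ref{L:forms}. Introduce variables $\xi=(\xi',\xi'')$, indexed like $H$, and write
$$\prod_{\gamma}\Big(\sum_i(\gamma^*t_i)\,\xi_i\Big)=\sum_\nu\theta_\nu\,\xi^\nu,$$
where $\gamma$ runs over representatives of $K_p/K'$. The coefficients $\theta_\nu$ have
no common zeros. They are $K_p$-invariant, so they descend to $\bar S$, and then by
normality to sections of a positive power of $\omega$ on $X$.

Let $x\in X\an$. Choose a lift $\tilde x\in\bar S_\infty\an$ and set $y:=\pi(\tilde x)$.
For each $\gamma$, let $(h_{\gamma,i})_i$ be the reduction of the point
$(H_i(\gamma y))_i\in\B{P}^n(\C{H}(y))$. By Lemma \ref{L:forms} and Gauss's lemma, the
homogeneous coordinates of $\red_\theta(x)$ are the coefficients of
$$\prod_\gamma\Big(\sum_i h_{\gamma,i}^e\,\xi_i\Big).$$
If $x\in Q$, then all $\gamma y$ lie in $Q'$, and this polynomial involves only the
variables $\xi''$. If $x\in B$, then all $\gamma y$ lie in $Y$, and it involves only the
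variables $\xi'$. So $\red_\theta(Q)$ and $\red_\theta(B)$ lie in disjoint linear
subspaces, which gives condition a).

Moreover, the coefficients lie in the residue field of $\C{H}(y)$. So for $x\in B$ the
point $\red_\theta(x)$ has dimension at most $s(y)$, which is less than $d-r$ by
Proposition \ref{P:size}. This gives condition b).
\end{proof}

\section{Theorems on algebraization and uniformization}

\subsection{Theorem on the algebraization}

We can now prove the Main Theorem of the introduction. For later use we allow coverings
which are not of congruence type.

\begin{Mains} \label{M:s}
Let $S'\to S$ be a connected finite \'etale covering, and let $U'$ be the preimage of the
basic locus. Then assertions a), b) and c) of the Main Theorem hold for
$U'\subset(S')\an$.
\end{Mains}

\begin{proof}
Let $X'$ be the normalization of $X$ in $S'$. The preimage of an $r$-tube under the
finite map $X'\to X$ is an $r$-tube. So $U'$ is $r$-concave by the First Main Theorem,
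and Theorem \ref{T:GAGA} applies.
\end{proof}

In particular, $U'$ is connected if $r\geq1$.

\subsection{Uniformization by subgroups of finite index}

\begin{Emp} \label{E:unif}
Suppose now that the datum is of Hodge type, that $K^p$ is neat and that $r\geq 1$. Let
$\{M_{K_p}\}$ be the tower of basic local Shimura varieties over $C$. By the
uniformization theorem (\cite{RZ} for PEL data, and \cite{PR,GLX,DHKZ} in general), the
basic locus of level $K$ is a finite disjoint union of spaces of the form
$$I(\B{Q})\bs[M_{K_p}\times G(\B{A}_f^p)/K^p],$$
compatibly with change of $K$. Here $I$ is an inner form of $G$ such that $I\ad(\B{R})$ is
compact, $I(\B{Q}_p)=J(\B{Q}_p)$ and $I(\B{A}_f^p)=G(\B{A}_f^p)$.

Since $U$ is connected, we get $U=\Gm\bs M$, where $M$ is a connected component of
$M_{K_p}$ and $\Gm$ is its stabilizer in $I(\B{Q})\cap aK^pa^{-1}$ for some
$a\in G(\B{A}_f^p)$. The group $\Gm$ acts on $M$ freely and properly discontinuously. Let
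$\omega_M$ be the canonical bundle of $M$. On the complex side, write
$S(\B{C})=\Dt\bs\C{D}$ with $\Dt\subset G\ad(\B{Q})$.
\end{Emp}

\begin{Maint} \label{M:t}
Suppose that $r\geq2$. Then there is a continuous surjection
$\widehat{\Dt}\to\widehat{\Gm}$ with the following properties. Let $\Gm'\subset\Gm$ be
any subgroup of finite index, let $\Dt'\subset\Dt$ be the preimage of its closure, and
set $S':=\Dt'\bs\C{D}$.

a) The quotient $\Gm'\bs M$ is isomorphic to the preimage of $U$ in $(S')\an$.

b) The algebra $\bigoplus_{n\geq0}H^0(M,\omega_M^n)^{\Gm'}$ is finitely generated, and its
$\Proj$ is the Baily--Borel compactification of $S'$.

c) For every finite-dimensional representation $W$ of $\Gm'$ over $C$, the flat bundle
$\Gm'\bs(M\times W)$ is the restriction of a unique algebraic flat bundle on $S'$.
\end{Maint}

\begin{proof}
By the Second Main Theorem and Riemann's existence theorem, the finite \'etale coverings
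of $U$ are classified by $\widehat{\Dt}$. The spaces $\Gm'\bs M$ are connected finite
\'etale coverings of $U$. This gives the surjection and a).

The Baily--Borel compactification of $S'$ is the normalization $X'$ of $X$ in $S'$, and
its boundary has codimension greater than $r$ by \ref{E:tubes} b). So the Second Main
Theorem gives
$$H^0(M,\omega_M^n)^{\Gm'}=H^0(\Gm'\bs M,\omega^n)=H^0(S',\omega^n)=H^0(X',\omega^n).$$
Since $\omega$ is ample on $X'$, we obtain b). Part c) is a case of the Second Main
Theorem.
\end{proof}

Call a subgroup of finite index in $\Gm$ a \emph{congruence subgroup} if it is open for
the topology induced by $I(\B{A}_f)$. The \emph{congruence kernel} of $\Dt$ is the
intersection in $\widehat{\Dt}$ of the fundamental groups of the components of deeper
level lying over $S$.

\begin{Cor} \label{C:csp}
Suppose that $r\geq2$ and that the congruence kernel of $\Dt$ has finite order $c$. Then
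for every subgroup $\Gm'\subset\Gm$ of finite index there is a congruence subgroup
$\Gm_1\subset\Gm$ with $[\Gm_1:\Gm_1\cap\Gm']\leq c$.
\end{Cor}

\begin{proof}
We may assume that $\Gm'$ is normal. By compactness, there is a component $S_1\to S$ of
some level $K_1\subset K$ whose fundamental group has the same image in $\Gm/\Gm'$ as the
congruence kernel. By \ref{E:unif}, the basic locus of $S_1$ is $\Gm_1\bs M_1$. Here $M_1$
is a component of $M_{K_{1,p}}$ lying over $M$, and $\Gm_1\subset\Gm$ is its stabilizer in
$I(\B{Q})\cap a_1K_1^pa_1^{-1}$ for some $a_1\in aK^p$. The stabilizer of $M_1$ in
$J(\B{Q}_p)$ is open, so $\Gm_1$ is a congruence subgroup.

The monodromy group of the covering $\Gm'\bs M\to U$, pulled back to $\Gm_1\bs M_1$, is
the image of $\Gm_1$ in $\Gm/\Gm'$. By the choice of $S_1$ it has order at most $c$.
\end{proof}

\subsection{Two examples}

\begin{Emp}
The corollary applies to some of the groups used in \cite{Va}. Let $F$ be a real
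quadratic field in which $p$ is inert, and let $E$ be a totally imaginary quadratic
extension of $F$ in which $p$ splits as $w\bar w$. Take the PEL datum of an isotropic
skew-Hermitian space of dimension three over $E$, with signatures $(1,2)$ and $(2,1)$ at
the two embeddings inducing $w$. Since $1+2$ is divisible by $3$, we have
$J\ad(\B{Q}_p)=\mathrm{PGL}_3(E_w)$ and $r=2$. The derived group of $G$ is isotropic and
has real rank two, so $\Dt$ has finite congruence kernel \cite{Ra}.

The group $I$ is a definite unitary group in three variables. Its $p$-arithmetic
subgroups uniformize compact ball quotients through Drinfeld's space, and they also
uniformize the basic locus of the non-compact fourfold $S$. Corollary \ref{C:csp} controls
their subgroups of finite index through the second uniformization.
\end{Emp}

\begin{Emp} \label{E:sharp}
The hypothesis $r\geq2$ cannot be dropped. Let $S$ be a Hilbert modular surface for a field
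$F$ in which $p$ is inert. Then $J\ad(\B{Q}_p)=\mathrm{PGL}_2(F_p)$ and $r=1$. The group
$\Gm$ is a non-trivial free group, so $U$ has connected cyclic coverings of every degree.
But $\Dt$ is an irreducible lattice of real rank two, so its abelianization is finite.
Hence only finitely many of these coverings extend to $S$.
\end{Emp}

\end{document}
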